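\documentclass[a4paper,12pt,parskip=half]{scrartcl}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,mathtools,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\providecommand{\R}{\mathbb{R}}
\providecommand{\Rsc}{\mathrm{R}}
\providecommand{\ex}{\mathrm{e}}
\providecommand{\Ct}{\mathrm{C}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\nm{\lVert}{\rVert}
\DeclarePairedDelimiter\sk{\langle}{\rangle}
\DeclarePairedDelimiter\interval{]}{[}
\DeclarePairedDelimiter\intervaL{]}{]}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
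\newtheorem*{rem*}{Remark}

\title{Removable singularities of instantaneously complete Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that sets of codimension four are removable in the initial data of the Ricci flow, in every dimension.
A flow which is complete for positive times and attains a smooth metric away from such a set is smooth up to time zero across the set.
No curvature bound is assumed on the flow or on the initial metric.
In particular, no instantaneously complete Ricci flow starts from the complement of a submanifold of codimension at least four in any Riemannian manifold.
For noncollapsed initial data with genuine singularities of codimension four, every complete Ricci flow preserves lower bounds on the scalar curvature and on Perelman's entropy.
\end{abstract}

On a surface, the Ricci flow can be started from any metric.
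Giesen and Topping \cite{GT} constructed a solution which is complete at all positive times even if the initial metric is not, and Topping \cite{Top} proved that it is the only one.
A puncture, for instance, opens up into a cusp.
Schulz \cite{S1,S2} asked how much of this theory survives in dimension $m\geq3$ and studied the question for the Yamabe flow.
He found instantaneously complete Yamabe flows on hyperbolic space and showed that none starts from the punctured sphere \cite[Theorem~3]{S1}.
Later he proved that the complement of a closed submanifold in a closed manifold admits one if and only if the codimension is less than $\frac{m+2}{2}$ \cite{S3}.

These results use the comparison principle for a scalar equation, which has no counterpart for the Ricci flow in dimension $m\geq3$.
Moreover, a complete Ricci flow may have unbounded curvature at every time.
Huang and Peng \cite{HP1,HP2} recently extended Perelman's entropy monotonicity and pseudolocality \cite{Per} to such flows when they are smooth and complete up to the initial time.
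Near a set which is missing from the initial manifold, one still has Chen's estimate $\Rsc\geq-\frac{m}{2t}$ for the scalar curvature \cite{Chen}, but it allows volumes to grow by the factor $(t/s)^{m/2}$ between the times $s$ and $t$.
One might therefore expect the critical codimension to increase with $m$, as it does for the Yamabe flow.
We show that it stays bounded.

\begin{defn*}
A smooth family $(g(t))_{t\in\intervaL{0,T}}$ of complete metrics on a connected manifold $M$ is a \emph{complete Ricci flow} if $\partial_tg=-2\Ric$.
Let $g_0$ be a Riemannian metric on a nonempty open set $U\subset M$.
The flow \emph{attains the initial data} $(U,g_0)$ if it extends smoothly to $U\times[0,T]$ with $g(0)=g_0$.
If $U=M$, it is called an \emph{instantaneously complete} Ricci flow starting from $g_0$.

A closed subset $N$ of a Riemannian manifold $X$ has \emph{codimension at least four} if for every compact $K\subset X$ there is a constant $C$ such that
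\begin{align}\label{eqn:codim}
\forall\delta\in\intervaL{0,1}:\quad\vol\{x\in K\mid\dist(x,N)<\delta\}\leq C\delta^4.
\end{align}
\end{defn*}

\begin{thm}[Removability]\label{thm:removability}
Let $(X,g_0)$ be any Riemannian manifold and let $N\subset X$ be a closed set of codimension at least four.
Suppose that $U=X\setminus N$ is identified with an open subset of a manifold $M$, and that a complete Ricci flow on $M$ attains the initial data $(U,g_0)$.
Then the inclusion $U\to M$ extends to a smooth open embedding $X\to M$, and the flow attains the initial data $(X,g_0)$.

In particular, if $X$ is closed, then $M=X$ and the flow is Hamilton's solution \cite{Ham82} starting from $g_0$.
\end{thm}

\begin{thm}[Nonexistence]\label{thm:nonexistence}
Let $(X,g_0)$ be any Riemannian manifold and let $N\subset X$ be a nonempty closed set of codimension at least four.
Then no instantaneously complete Ricci flow on $X\setminus N$ starts from $g_0$.
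\end{thm}

\begin{rem*}
The manifold $X$ may be incomplete, and nothing is assumed about the topology of $M$.
For $m\geq7$, the complement of a closed submanifold of codimension four in a closed manifold carries an instantaneously complete Yamabe flow by \cite{S3}, but no such Ricci flow.

Both theorems fail in codimension two, as the product of $\R^{m-2}$ with the Giesen--Topping flow of the punctured plane shows.
Our method does not decide the case of codimension three.
\end{rem*}

The main estimates do not need $g_0$ to be smooth across $N$.
Let $X$ be a locally compact metric space and let $U\subset X$ be open and dense.
Suppose that $U$ is a manifold of dimension $m\geq3$ with a Riemannian metric $g_0$ which locally induces the distance of $X$.
We call $X$ \emph{admissible} if $N=X\setminus U$ satisfies \eqref{eqn:codim}, with volume measured in $U$, and if for every compact $K\subset X$ there is a constant $C$ such that
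\begin{align}\label{eqn:sobolev}
\Rsc_{g_0}\geq-C\quad\text{in }K\cap U,\qquad
\nm{\phi}_{L^{2m/(m-2)}}^2\leq C\int_U\bigl(\abs{\nabla\phi}^2+\phi^2\bigr)
\end{align}
for all $\phi\in\Ct_c^\infty(U)$ supported in $K$.
We write $\mu$ for Perelman's entropy, which is recalled in Section~\ref{sec:harnack}.

\begin{thm}[Singular initial data]\label{thm:singular}
Let $X$ be an admissible space whose closed balls are compact.
Then every complete Ricci flow on a manifold $M$ which attains the initial data $(U,g_0)$ has the following properties.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item\label{it:entropy} $\mu(M,g(t),\tau)\geq\mu(U,g_0,\tau+t)$ for all $t\in\intervaL{0,T}$ and $\tau>0$.
\item\label{it:scalar} $\Rsc_{g(t)}\geq\inf_U\Rsc_{g_0}$ in $M$ for all $t\in\intervaL{0,T}$.
\item\label{it:connected} The flow attains no initial data on any open set disjoint from $U$.
\end{enumerate}
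\end{thm}

\begin{rem*}
Cones of dimension $m\geq4$ with closed link and nonnegative scalar curvature are admissible.
So are noncollapsed limits of Einstein manifolds with bounded Einstein constants, by the volume estimate of Jiang and Naber \cite{JN}.

Scalar curvature bounds have been carried across singular sets, even of lower codimension, by Shi and Tam \cite{ST}, Lee and Tam \cite{LT1} and Burkhardt-Guim \cite{BG}.
Those results concern a specific Ricci--DeTurck flow which stays uniformly close to a smooth background metric.
For asymptotically conical gradient expanding solitons, statements related to \ref{it:entropy} and \ref{it:scalar} can be found in the work of Bamler and Chen \cite{BC}.
Theorem~\ref{thm:singular} applies to every complete flow.
\end{rem*}

The idea is to make no estimate of the geometry near $N$ at first.
Instead we follow a solution $u$ of the conjugate heat equation back to time zero.
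Whatever happens near $N$, its mass does not increase, so $\sqrt{u}$ is square integrable on $(U,g_0)$.
Perelman's differential Harnack inequality says that $\sqrt u$ is subharmonic up to lower order terms.
Sets of codimension four are removable for square integrable subharmonic functions, regardless of the dimension.
Hence very little of the mass of $u$ ends up near $N$, and this leads to a maximum principle which ignores $N$.
In codimension three the function $\dist(\cdot,N)^{-1}$ obstructs this argument.

\section{The Harnack inequality}\label{sec:harnack}

From now on, $(g(t))_{t\in\intervaL{0,T}}$ is a complete Ricci flow on a manifold $M$ of dimension $m\geq3$.
Derivatives and integrals at time $t$ refer to $g(t)$.
We set
\[
\Box=\partial_t-\Delta,\qquad\Box^*=-\partial_t-\Delta+\Rsc.
\]
Let $H(x,t;y,s)>0$ be the minimal heat kernel, that is, the increasing limit of the Dirichlet heat kernels of an exhaustion \cite[Theorem 24.40]{Chow}.
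It solves $\Box H=0$ in $(x,t)$ and $\Box^*H=0$ in $(y,s)$, has the semigroup property, and satisfies $\int H(x,t;\cdot,s)\leq1$.

For $\tau>0$ we define
\[
E_\tau(w)=\tau(-4\Delta w+\Rsc w)-w\log w^2-\bigl(m+\tfrac m2\log(4\pi\tau)\bigr)w.
\]
Perelman's functional is $\mathcal W(w,\tau)=\int wE_\tau(w)$, where the Laplacian is integrated by parts if $w$ is only Lipschitz.
For an open set $D$, the entropy $\mu(D,g,\tau)$ is the infimum of $\mathcal W(w,\tau)$ over $w\in\Ct_c^\infty(D)$ with $\int w^2=1$.
Suppose that $w>0$ is smooth, that $\eta$ is Lipschitz with compact support in $D$, and that $b=\int\eta^2w^2\in\intervaL{0,1}$.
Since $\mathcal W(\eta w,\tau)=b\,\mathcal W(\eta w/\sqrt b,\tau)-b\log b$, we have
\begin{align}\label{eqn:localise}
b\,\mu(D,g,\tau)\leq\mathcal W(\eta w,\tau)=\int\eta^2wE_\tau(w)+\int\bigl(4\tau\abs{\nabla\eta}^2-\eta^2\log\eta^2\bigr)w^2.
\end{align}

Fix $t_1\in\intervaL{0,T}$, $\tau_1>0$ and a smooth bounded domain $D\subset M$.
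We abbreviate $\mu_D=\mu(D,g(t_1),\tau_1)$ and $\tau=\tau_1+t_1-t$.
By a theorem of Rothaus \cite{Rot}, there is a function $w_1\in\Ct^0(\overline D)$ which vanishes on $\partial D$, is smooth and positive in $D$, and satisfies $\int w_1^2=1$ and $E_{\tau_1}(w_1)=\mu_Dw_1$.
We extend it by zero and define
\begin{align}\label{eqn:u}
u(y,t)=\int H(\cdot,t_1;y,t)\,w_1^2\quad\text{for }0<t<t_1,\qquad u(\cdot,t_1)=w_1^2.
\end{align}
Then $\Box^*u=0$ and $\int u(\cdot,t)\leq1$.

\begin{prop}[Harnack inequality]\label{prop:harnack}
The function $w=\sqrt u$ satisfies $E_\tau(w)\leq\mu_Dw$ in $M\times\interval{0,t_1}$.
\end{prop}

For flows of bounded curvature this form of Perelman's inequality \cite[\S\,9]{Per} is due to Wang \cite{Wang}.
Without curvature bounds, the corresponding monotonicity of $\mathcal W$ is proved in \cite{HP1}, but we need the pointwise statement.
It fails for Dirichlet solutions near the boundary of their domain.
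We therefore confine the solution by a potential, chosen so that it controls its own error terms.

\subsection{Absorbing potentials on bounded domains}

Let $0<s_0<s<t_1$ and let $\Omega\subset M$ be a smooth bounded domain with $\partial\Omega\neq\emptyset$.
Let $\rho>0$ be a smooth function on $\Omega$ which agrees near $\partial\Omega$ with the $g(t_1)$-distance from $\partial\Omega$.

\begin{lem}\label{lem:potential}
There is a smooth function $V\geq0$ on $\Omega\times[s_0,t_1]$ with $\Box V=-\frac12V^2$ such that, near $\partial\Omega$ and for $t\in[s,t_1]$,
\[
C^{-1}\leq\rho^2V\leq C,\qquad\rho^3\abs{\nabla V}+\rho^4\abs{\partial_tV}\leq C,
\]
where $C$ may depend on $\Omega$.
As $\Omega$ exhausts $M$, the functions $V$ converge locally smoothly to zero.
\end{lem}

\begin{proof}
Let $V_k$ solve the equation with $V_k(\cdot,s_0)=0$ and $V_k=k(t-s_0)$ on $\partial\Omega$.
The sequence increases and stays below the supersolution $C\rho^{-2}$, where $C$ is large.
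Let $V$ be its limit.

For $c,\delta>0$ consider $Z=c(\rho+\delta)^{-2}-(t-s_0)^{-1}$.
Where $Z>0$, we have $(\rho+\delta)^2<cT$ and
\[
(\rho+\delta)^4\bigl(\Box Z+\tfrac12Z^2\bigr)\leq-6c\abs{\nabla\rho}^2+2c(\rho+\delta)\abs{\Delta\rho}+\tfrac32c^2.
\]
This is negative if $c$ is small, independently of $\delta$.
For large $k$ we have $Z\leq V_k$ on the parabolic boundary and hence everywhere.
Thus $V\geq c\rho^{-2}-(t-s_0)^{-1}$.
The derivative bounds follow from interior estimates at scale $\rho$.
The last claim follows from the local bound in Lemma~\ref{lem:MP}\,\ref{it:quadratic} and interior estimates.
\end{proof}

\subsection{An integral estimate}

\begin{lem}\label{lem:integral}
Let $\lambda\in\R$ and $0\leq\phi\in\Ct_c^\infty(M)$ with $\phi\not\equiv0$.
Let $w^2$ be given by \eqref{eqn:u} with $\phi$ in place of $w_1$.
Then for $0<s<t_1$,
\[
\int\bigl(wE_\tau(w)-\lambda w^2\bigr)_+\Big|_{t=s}\leq\int\bigl(\phi E_{\tau_1}(\phi)-\lambda\phi^2\bigr)_+\Big|_{t=t_1}.
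\]
\end{lem}

\begin{proof}
We assume that $M$ is noncompact; otherwise the same proof works with $\Omega=M$ and $V=0$.
Let $\Omega\supset\supp\phi$ and $V$ be as in Lemma~\ref{lem:potential}.
On smooth domains $\Omega'\Subset\Omega$ containing $\supp\phi$ we solve
\[
\Box^*u'+Vu'=0,\qquad u'(\cdot,t_1)=\phi^2,\qquad u'|_{\partial\Omega'}=0.
\]
The outer normal derivative of $u'$ is nonpositive.
Therefore $\int u'\leq\int\phi^2$ and
\[
\frac{\mathrm d}{\mathrm dt}\int_{\Omega'}Vu'\geq\int_{\Omega'}(\Box V+V^2)u'=\frac12\int_{\Omega'}V^2u'.
\]
As $\Omega'$ exhausts $\Omega$, the functions $u'$ increase to a solution $\tilde u\leq w^2$.
It is smooth in $\Omega\times[s,t_1]$, positive for $t<t_1$, and satisfies
\begin{align}\label{eqn:V2}
\int_s^{t_1}\!\!\int_\Omega V^2\tilde u\leq2\varepsilon_\Omega,\qquad\varepsilon_\Omega\coloneqq\int V(\cdot,t_1)\phi^2.
\end{align}

\emph{The differential inequality.}
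Write $\tilde u=(4\pi\tau)^{-m/2}\ex^{-f}$ and
\[
\Theta=\tau\bigl(2\Delta f-\abs{\nabla f}^2+\Rsc\bigr)+f-m,\qquad\text{so that}\quad\Theta\tilde u=\sqrt{\tilde u}\,E_\tau\bigl(\sqrt{\tilde u}\bigr).
\]
For any function $F$ we have $(\Box^*+V)(F\tilde u)=\tilde u\,\mathcal DF$, where $\mathcal D=-\partial_t-\Delta+2\sk{\nabla f,\nabla\,\cdot\,}$.
Compared with the case $V=0$, the equation for $-\partial_tf$ contains the additional term $V$.
Perelman's identity \cite[Proposition 9.1]{Per} thus becomes
\begin{align}\label{eqn:perelman}
\mathcal D\Theta=-2\tau\abs[\Big]{\Ric+\nabla^2f-\frac{g}{2\tau}}^2+2\tau\Delta V-2\tau\sk{\nabla f,\nabla V}+V.
\end{align}
Adding $\mathcal D(\tau V)$ cancels the gradient term and gives $\mathcal D(\Theta+\tau V)\leq2V-\tau\Box V$.
By Kato's inequality, the function $Y=(\Theta+\tau V-\lambda)_+\tilde u$ satisfies
\begin{align}\label{eqn:Y}
\Box^*Y\leq\bigl(2V+\tfrac\tau2V^2\bigr)\tilde u
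\end{align}
in the sense of distributions.

\emph{Boundary terms.}
We have
\[
\Theta\tilde u=\tau\Bigl(-2\Delta\tilde u+\frac{\abs{\nabla\tilde u}^2}{\tilde u}+\Rsc\tilde u\Bigr)-\tilde u\log\tilde u-\bigl(m+\tfrac m2\log(4\pi\tau)\bigr)\tilde u.
\]
Since $\tilde u\geq0$, Taylor's formula along geodesics shows that at the centre of a ball $B\subset\Omega$ of radius $r_0$,
\begin{align}\label{eqn:glaeser}
\abs{\nabla\tilde u}^2/\tilde u\leq C\bigl(r_0^{-2}\tilde u+\sup\nolimits_B\abs{\nabla^2\tilde u}\bigr).
\end{align}
At the zeros of $\phi$ the Hessian of $\phi^2$ vanishes.
Hence \eqref{eqn:glaeser} implies that $Y$ is continuous up to $t=t_1$, with value $(\phi E_{\tau_1}(\phi)+\tau_1V\phi^2-\lambda\phi^2)_+$.

Near $\partial\Omega$ we extend $\tilde u$ by zero to $t>t_1$, keeping the coefficients of its equation constant in time.
By Lemma~\ref{lem:potential}, these coefficients are uniformly Lipschitz after parabolic rescaling by $\rho$.
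Let $\delta\leq\rho(x)\leq2\delta$ with $\delta$ small, and let $B=B_{g(t_1)}(x,\frac\delta4)$.
The local $L^1$--$L^\infty$ estimate and Schauder estimates give
\[
\sup_{B\times\{t\}}\bigl(\tilde u+\delta^2\abs{\nabla^2\tilde u}\bigr)\leq C\delta^{-m-2}\int_t^{t+\delta^2}\!\!\int_{2B}\tilde u.
\]
We combine this with \eqref{eqn:glaeser} and the inequality $-\tilde u\log\tilde u\leq\delta^{-2}\tilde u+\ex^{-1/\delta^2}$, and integrate.
Since $V\geq C^{-1}\rho^{-2}$, we obtain
\begin{align}\label{eqn:flux}
\frac1{\delta^2}\int_s^{t_1}\!\!\int_{\{\delta\leq\rho\leq2\delta\}}Y
\leq\frac{C}{\delta^4}\int_s^{t_1}\!\!\int_{\{\rho\leq4\delta\}}\tilde u+o(1)
\leq C\int_s^{t_1}\!\!\int_{\{\rho\leq4\delta\}}V^2\tilde u+o(1).
\end{align}
By \eqref{eqn:V2}, the right-hand side tends to zero as $\delta\searrow0$.

\emph{Conclusion.}
We test \eqref{eqn:Y} with a function of $\rho/\delta$ which vanishes for $\rho\leq\delta$ and equals one for $\rho\geq2\delta$.
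Its Laplacian is bounded by $C\delta^{-2}$, so \eqref{eqn:flux} yields
\[
\int_\Omega Y(\cdot,s)\leq\int\bigl(\phi E_{\tau_1}(\phi)-\lambda\phi^2\bigr)_++\tau_1\varepsilon_\Omega+\int_s^{t_1}\!\!\int_\Omega\bigl(2V+\tfrac\tau2V^2\bigr)\tilde u.
\]
Now let $\Omega$ exhaust $M$.
Then $\varepsilon_\Omega\to0$, and the last term tends to zero by \eqref{eqn:V2} and the Cauchy--Schwarz inequality.
On any fixed bounded domain, $\tilde u$ is at least $\ex^{-T\sup V}$ times the Dirichlet solution without potential.
Hence $\tilde u\to w^2$, and the convergence is locally smooth by interior estimates.
Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harnack}]
Let $\vartheta$ be smooth and convex with $\vartheta(z)=0$ for $z\leq1$ and $\vartheta'(z)=1$ for $z\geq2$.
Then $\phi_\varepsilon=\varepsilon\vartheta(w_1/\varepsilon)$ belongs to $\Ct_c^\infty(D)$, converges uniformly to $w_1$, and satisfies $-\Delta\phi_\varepsilon\leq\abs{\Delta w_1}$.
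The Euler--Lagrange equation shows that $\Delta w_1$ is bounded.
Therefore $(\phi_\varepsilon E_{\tau_1}(\phi_\varepsilon)-\mu_D\phi_\varepsilon^2)_+$ is uniformly bounded and tends to zero pointwise.
We apply Lemma~\ref{lem:integral} with $\lambda=\mu_D$ and let $\varepsilon\searrow0$.
\end{proof}

\section{Singular initial data}

This section proves Theorem~\ref{thm:singular} together with local estimates for later use.
Let $X$ be admissible and suppose that the flow attains the initial data $(U,g_0)$.
Balls in $X$ need not be relatively compact.
By a \emph{cutoff function} we mean a nonzero Lipschitz function $X\to[0,1]$ with compact support.
We set
\[
r=\dist(\cdot,N),\qquad\sigma_\delta=\min\bigl\{1,(r/\delta-1)_+\bigr\}.
\]
If $\zeta$ is a cutoff function, then $\sigma_\delta\zeta$ has compact support in $U$.

The functions $u$ from \eqref{eqn:u} and $H(x,t;\cdot,\cdot)$ are positive solutions of the conjugate heat equation with mass at most one.
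By interior estimates they extend smoothly to $U\times\{0\}$, and they are positive there by the strong maximum principle.
For bounded measurable $\phi$ on $U$ and $0\leq s<t$ we define
\[
P_s\phi(x,t)=\int_UH(x,t;\cdot,s)\,\phi,\qquad P=P_0.
\]
Then $P1_U\leq1$.
If $\phi$ has compact support in $U$, then $P_s\phi\to P\phi$ pointwise and boundedly as $s\searrow0$, hence locally smoothly.
Passing to the limit, first in $s$ and then in the support, we see that $\Box P\phi=0$ and
\begin{align}\label{eqn:duality}
\forall t\in\intervaL{0,t_1}:\quad\int_M(P\phi)\,u\,\Big|_t=\int_U\phi\,u(\cdot,0)
\end{align}
for all bounded $\phi$.
If $\phi$ is Lipschitz with compact support in $U$, Lemma~\ref{lem:gradient} gives
\begin{align}\label{eqn:BE}
\abs{\nabla P\phi}^2\leq P\abs{\nabla\phi}_{g_0}^2.
\end{align}
For $\phi\in\Ct_c^\infty(U)$ we have $\abs{P\phi-\phi}\leq Ct$ by Lemma~\ref{lem:MP}\,\ref{it:bounded}.
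Let $\chi\colon U\to[0,1]$ be continuous.
Approximating $\chi$ and $1-\chi$ from below and using $P1_U\leq1$, we find
\begin{align}\label{eqn:initial}
P\chi(\cdot,t)\to\chi\quad\text{locally uniformly in $U$ as }t\searrow0.
\end{align}

\subsection{Integrability at time zero}

The next lemma is a nonlinear variant of the classical removability theorem for square integrable harmonic functions (see \cite{HaPo}).
Its first step is where codimension four is needed.

\begin{lem}[Mass near the singular set]\label{lem:mass}
Let $u$ be given by \eqref{eqn:u}.
For every compact $K\subset X$ and every $\varepsilon>0$ there is a constant $C$ such that for all $\delta\in\intervaL{0,1}$,
\[
\int_{K\cap\{0<r<\delta\}}u(\cdot,0)\leq C\delta^{4-\varepsilon}.
\]
\end{lem}

\begin{proof}
Let $w=\sqrt{u(\cdot,0)}$, so that $\int_Uw^2\leq1$.
By \eqref{eqn:codim} and H\"older's inequality, it suffices to prove that $w^p$ is integrable on compact subsets of $X$ for every finite $p$.
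Let $\zeta$ be a cutoff function.
The inequality of Proposition~\ref{prop:harnack} persists on $U\times\{0\}$.
With the lower bound on $\Rsc_{g_0}$ it gives
\begin{align}\label{eqn:subharmonic}
-\Delta w\leq Cw(1+\log_+w)\quad\text{in }U\cap\supp\zeta.
\end{align}

\emph{Step 1.}
Let $\eta=\zeta\sigma_{\delta/2}(1-\sigma_{2\delta})$ and $S_\delta=\supp\zeta\cap\{0<r\leq4\delta\}$.
Then
\begin{align*}
\int\abs{\nabla(\eta w)}^2&=\int\abs{\nabla\eta}^2w^2-\int\eta^2w\Delta w\\
&\leq\frac{C}{\delta^2}\int_{S_\delta}w^2+C\nm{\log_+w}_{L^{m/2}(S_\delta)}\nm{\eta w}_{L^{2m/(m-2)}}^2.
\end{align*}
We have $(\log_+w)^{m/2}\leq Cw^2$ and $\int_{S_\delta}w^2\to0$.
For small $\delta$, the Sobolev inequality \eqref{eqn:sobolev} therefore allows us to absorb the last term.
It follows that $\int_{\{\delta\leq r\leq2\delta\}}\zeta^2\abs{\nabla w}^2=o(\delta^{-2})$.
By \eqref{eqn:codim},
\begin{align}\label{eqn:noflux}
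\int\zeta^2\abs{\nabla\sigma_\delta}\abs{\nabla w}\leq\delta^{-1}\,(C\delta^4)^{\frac12}\,o(\delta^{-1})\to0\quad\text{as }\delta\searrow0.
\end{align}

\emph{Step 2.}
Suppose that $w^p$ is integrable on compact subsets of $X$ for some $p\geq2$.
For $k\geq2$ we test \eqref{eqn:subharmonic} with the bounded function $\sigma_\delta\zeta^2(\frac1k-\frac1w)_+$.
The term containing $\nabla\sigma_\delta$ tends to zero by \eqref{eqn:noflux}.
On $\{w>k\}$ we use
\[
\frac2k\zeta\abs{\nabla\zeta}\abs{\nabla w}\leq\frac{\zeta^2\abs{\nabla w}^2}{2w^2}+2\abs{\nabla\zeta}^2\frac{w^2}{k^2},\qquad
\frac wk(1+\log w)\leq C\,\frac{w^2}{k^2}\log k.
\]
In the limit $\delta\searrow0$ this gives
\[
\int\zeta^2\abs[\Big]{\nabla\log_+\frac wk}^2\leq C\log k\int_{\supp\zeta\cap\{w>k\}}\frac{w^2}{k^2}\leq Ck^{-p}\log k.
\]
We apply \eqref{eqn:sobolev} to $\sigma_\delta\zeta\min\{1,\log_+\frac wk\}$.
Since $\int\zeta^2\abs{\nabla\sigma_\delta}^2\leq C\delta^2\to0$, we obtain
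\[
\vol\{\zeta=1,\ w>\ex k\}\leq C\bigl(k^{-p}\log k\bigr)^{\frac{m}{m-2}}.
\]
As $\zeta$ is arbitrary, the exponent $p$ improves to $\frac{m-1}{m-2}p$.
We start with $p=2$ and iterate.
\end{proof}

\subsection{Entropy and gradient estimates}

\begin{lem}[Entropy estimate]\label{lem:entropy}
Let $\zeta$ be a cutoff function supported in an open set $O\subset X$.
Let $u$ be given by \eqref{eqn:u}, and set $b=\int_U\zeta^2u(\cdot,0)$ and $\tau_0=\tau_1+t_1$.
Then
\[
\mu(O\cap U,g_0,\tau_0)\leq\mu_D+\frac1b\int_U\bigl(4\tau_0\abs{\nabla\zeta}^2-\zeta^2\log\zeta^2\bigr)u(\cdot,0).
\]
\end{lem}

\begin{proof}
We apply \eqref{eqn:localise} at time zero with $\eta=\sigma_\delta\zeta$ and use $E_{\tau_0}(w)\leq\mu_Dw$.
By Lemma~\ref{lem:mass},
\begin{align}\label{eqn:capacity}
\int_U\zeta^2\abs{\nabla\sigma_\delta}^2u(\cdot,0)\leq C\delta,
\end{align}
so we may let $\delta\searrow0$.
\end{proof}

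\begin{lem}[Gradient estimate]\label{lem:lipschitz}
If a cutoff function $\chi$ is $\ell$-Lipschitz, then $\abs{\nabla P\chi}\leq\ell$ in $M\times\intervaL{0,T}$.
\end{lem}

\begin{proof}
The functions $P(\sigma_\delta\chi)$ increase to $P\chi$ as $\delta\searrow0$, and hence converge locally smoothly.
By \eqref{eqn:BE},
\[
\abs{\nabla P(\sigma_\delta\chi)}\leq\ell+\bigl(P(\chi^2\abs{\nabla\sigma_\delta}^2)\bigr)^{\frac12}.
\]
By \eqref{eqn:duality} and \eqref{eqn:capacity}, the last term at time $t_1$ tends to zero in $L^2$ with weight $w_1^2$.
This weight is positive in $D$, and $D$ and $t_1$ are arbitrary.
\end{proof}

\subsection{A maximum principle across the singular set}

Distances in $(M,g(t))$ are not yet related to distances in $X$.
We therefore localise with the functions $P\chi$.
For flows which are smooth at time zero, related local maximum principles were proved by Lee and Tam \cite{LT2}.

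\begin{prop}[Maximum principle]\label{prop:MP}
Let $\chi$ be an $\ell$-Lipschitz cutoff function with $\ell>0$, and let $h=P\chi$.
Let $a\in\interval{0,1}$, $0\leq\beta<2$, $A>0$ and $T'\in\intervaL{0,T}$.
Let $q$ be continuous on $M\times\intervaL{0,T'}$ and suppose that
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $q$ is smooth with $\Box q\leq0$ and $q\leq At^{-\beta}$ in $\{h>a\}\cap\{q>0\}$,
\item $q_+(\cdot,t)\to0$ locally uniformly in $U\cap\{\chi>0\}$ as $t\searrow0$.
\end{enumerate}
Then
\[
q\leq\Psi[h,a,\ell]\coloneqq At^{-\beta}\exp\Bigl(6-\frac{h-a}{\ell\sqrt t}\Bigr)\quad\text{in }\{h>a\}.
\]
\end{prop}

\begin{proof}
Let $z=(h-a)/(\ell\sqrt t)$ and $\Psi=\Psi[h,a,\ell]$.
From $\Box h=0$ and $\abs{\nabla h}\leq\ell$ we obtain
\[
\Box\Psi=\frac\Psi t\Bigl(\frac z2-\beta-\frac{\abs{\nabla h}^2}{\ell^2}\Bigr)\geq0\quad\text{where }z\geq6.
\]
Where $z\leq6$, we have $\Psi\geq At^{-\beta}$.
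Let $\tilde q=(q-\Psi)_+$ in $\{h>a\}$ and $\tilde q=0$ elsewhere.
Then $\tilde q$ is continuous, $\tilde q\leq At^{-\beta}$, and $\Box\tilde q\leq0$ where $\tilde q>0$.
By \eqref{eqn:initial}, $\tilde q(\cdot,t)\to0$ locally uniformly in $U$.
We have to show that $\tilde q=0$.

Let $\delta<\frac1{2\ell}$.
For small $s>0$, the function $P_s(\sigma_\delta\chi)$ has gradient at most $\frac2\delta$ by Lemma~\ref{lem:gradient}.
By the computation above, $\tilde q-\Psi[P_s(\sigma_\delta\chi),\frac a2,\frac2\delta]$ is a subsolution wherever it is positive.
It is bounded from above on $M\times[s,T']$.
At time $s$ it is negative outside the support of $\sigma_\delta\chi$, which is a compact subset of $U$.
We apply Lemma~\ref{lem:MP}\,\ref{it:bounded} and let $s\searrow0$.
This gives
\[
\tilde q\leq\Psi\bigl[h_\delta,\tfrac a2,\tfrac2\delta\bigr],\qquad h_\delta\coloneqq P(\sigma_\delta\chi)\leq h.
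\]
At a point where $\tilde q>0$ we have $h>a$, so either $h_\delta\geq\frac34a$ or $h-h_\delta\geq\frac14a$.
Consequently,
\[
\tilde q\leq At^{-\beta}\Bigl(\exp\Bigl(6-\frac{a\delta}{8\sqrt t}\Bigr)+\frac4a(h-h_\delta)\Bigr).
\]
Let $u$ be given by \eqref{eqn:u} with $t_1\leq T'$.
By \eqref{eqn:duality} and Lemma~\ref{lem:mass},
\[
\int_M\tilde q\,u\,\Big|_t\leq Ct^{-\beta}\Bigl(\exp\Bigl(-\frac{a\delta}{8\sqrt t}\Bigr)+\delta^{4-\varepsilon}\Bigr).
\]
We choose $\delta=t^{1/2-\varepsilon}$.
Since $\beta<2$, the right-hand side tends to zero as $t\searrow0$ if $\varepsilon$ is small.
On the other hand, Lemma~\ref{lem:MP}\,\ref{it:bounded} gives $\tilde q(x,t_1)\leq\int H(x,t_1;\cdot,t)\,\tilde q(\cdot,t)$.
The left-hand side is therefore at least $\int\tilde q(\cdot,t_1)w_1^2$.
Hence $\tilde q(\cdot,t_1)=0$ in $D$, where $D$ and $t_1$ are arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
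Fix $o\in X$.
The functions $\zeta_L=\min\{1,(2-\dist(o,\cdot)/L)_+\}$ are $\frac1L$-Lipschitz cutoff functions and increase to $1$ as $L\to\infty$.

Lemma~\ref{lem:entropy} with $\zeta=\zeta_L$ gives $\mu(U,g_0,\tau_1+t_1)\leq\mu(D,g(t_1),\tau_1)$ in the limit.
Taking the infimum over $D$ proves \ref{it:entropy}.

By Lemma~\ref{lem:lipschitz}, the function $P1_U=\lim P\zeta_L$ has zero gradient.
It solves the heat equation and $M$ is connected, so it is constant.
By \eqref{eqn:initial} it equals $1$.
Suppose that the flow attains initial data on an open set $U'$ disjoint from $U$.
Then $H$ extends positively to $U'\times\{0\}$ as well, and $P1_U+P1_{U'}\leq1$ is a contradiction.
This proves \ref{it:connected}.

For \ref{it:scalar} we may assume that the infimum is finite, and we set $q=\inf_U\Rsc_{g_0}-\Rsc$.
We have $\Box\Rsc=2\abs{\Ric}^2\geq\frac2m\Rsc^2$.
Thus $\Box q\leq0$, and $q\leq A/t$ by Lemma~\ref{lem:MP}\,\ref{it:quadratic} applied to $-\Rsc$.
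We use Proposition~\ref{prop:MP} with $\chi=\zeta_L$, $\ell=\frac1L$, $a=\frac12$ and $\beta=1$.
Since $P\zeta_L\to1$, letting $L\to\infty$ gives $q\leq0$.
\end{proof}

\section{Removability}

We now work in the setting of Theorem~\ref{thm:removability}.
Treating each component separately, we may assume that $X$ is connected, and hence admissible.
We fix a smooth cutoff function $\chi$ with a Lipschitz constant $\ell>0$ and set $h=P\chi$.
The aim is to bound the curvature where $h$ is large.

\subsection{A scale invariant curvature bound}

\begin{lem}[Almost Euclidean entropy]\label{lem:euclidean}
For every $\varepsilon>0$ there is $\tau_*>0$ with the following property.
If $t_1+\tau_1\leq\tau_*$ and $D\subset\{h(\cdot,t_1)>\frac14\}$ is a smooth bounded domain, then $\mu(D,g(t_1),\tau_1)\geq-\varepsilon$.
\end{lem}

\begin{proof}
Choose cutoff functions $\zeta'$ and $\zeta$ with $\zeta'=1$ on $\supp\chi$ and $\zeta=1$ near $\supp\zeta'$.
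Proposition~\ref{prop:MP} applies to $q=1-P\zeta'$ with $a=\frac18$ and $\beta=0$.
It shows that $P\zeta'\to1$ uniformly on $\{h>\frac14\}$ as $t\searrow0$.
By \eqref{eqn:duality}, $\int\zeta'u(\cdot,0)\to1$ as $t_1\searrow0$, uniformly in $D$ and $\tau_1$.
The total mass of $u(\cdot,0)$ is at most one.
In Lemma~\ref{lem:entropy} we therefore have $b\to1$, and the integral tends to zero.

Let $O\Subset X$ be a neighbourhood of $\supp\zeta$.
It embeds isometrically in a closed manifold of the same dimension, whose entropy tends to zero as $\tau_0\searrow0$ by \cite[\S\,3.1]{Per}.
Thus $\liminf_{\tau_0\searrow0}\mu(O\cap U,g_0,\tau_0)\geq0$.
\end{proof}

The passage from entropy to curvature follows Perelman \cite[\S\,10]{Per}; see also \cite{HP1}.
Here the point selection has to respect the function $h$.

\begin{lem}\label{lem:pseudolocality}
As $t\searrow0$, we have $t\abs{\Rm}\to0$ uniformly on $\{h\geq\frac12\}$.
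\end{lem}

\begin{proof}
Otherwise there are $\alpha\in\interval{0,1}$ and a sequence of points $(x_0,t_0)$ in $\{h\geq\frac12\}$ with $t_0\to0$ and $Q_0\coloneqq\abs{\Rm}(x_0,t_0)\geq2\alpha/t_0$.
We suppress the index of the sequence.
Let $s=t_0/2$ and $\Lambda=Q_0^{1/4}$.
Let $d$ be a function on $M\times[s,t_0]$ as in Lemma~\ref{lem:distance}, and set
\[
\varrho=\frac{1-h}{2\ell}+\varepsilon d.
\]
Here $\varepsilon\in\intervaL{0,\frac12}$ is so small that $\varrho(x_0,t_0)\leq\frac5{16\ell}$.
The function $\varrho$ is nonnegative, proper, $1$-Lipschitz in space, and a supersolution in the barrier sense.

Let $S$ be the set of points in $M\times\intervaL{s,t_0}$ where $\abs{\Rm}\geq\alpha/(t-s)$.
It contains $(x_0,t_0)$, and we start from this point.
Given $(\bar x,\bar t)\in S$, write $Q=\abs{\Rm}(\bar x,\bar t)$ and $\bar\varrho=\varrho(\bar x,\bar t)$.
If some point of $S$ satisfies $t\leq\bar t$, $\varrho\leq\bar\varrho+\Lambda Q^{-1/2}$ and $\abs{\Rm}>4Q$, we move to that point.
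In the whole process $\varrho$ increases by at most $2\Lambda Q_0^{-1/2}$.
The points thus stay in a compact set, and the process ends.
For the final point we have $\abs{\Rm}\leq4Q$ in
\[
\mathcal P=\bigl\{\varrho\leq\bar\varrho+\Lambda Q^{-\frac12},\ \bar t-\tfrac{\alpha}{2Q}\leq t\leq\bar t\bigr\},
\]
because $\abs{\Rm}<2Q$ in $\mathcal P\setminus S$.
For small $t_0$ we have $\varrho<\frac3{8\ell}$ in $\mathcal P$, and hence $\mathcal P\subset\{h>\frac14\}$.

We claim that $\mathcal P$ contains $B_{g(\bar t)}(\bar x,\frac12\Lambda Q^{-1/2})\times[\bar t-\frac\alpha{2Q},\bar t]$.
Let $y$ be in this ball.
Let $t'\geq\bar t-\frac{\alpha}{2Q}$ be minimal such that $\varrho(y,\cdot)\leq\bar\varrho+(\Lambda-1)Q^{-1/2}$ on $[t',\bar t]$.
During this interval, the balls of radius $r_0=\frac12Q^{-1/2}$ around $y$ lie in $\mathcal P$.
Lemma~\ref{lem:distance} gives
\[
\varrho(y,t')\leq\bar\varrho+\bigl(\tfrac12\Lambda+4m\bigr)Q^{-\frac12}.
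\]
For large $\Lambda$ this forces $t'=\bar t-\frac\alpha{2Q}$, as claimed.

We rescale the flows by $Q$ around $(\bar x,\bar t)$.
Lemma~\ref{lem:euclidean} applies in the cylinders just found.
In particular, they are uniformly noncollapsed by the argument of \cite[\S\,4]{Per}.
By Shi's estimates \cite{Shi} and Hamilton's compactness theorem \cite{Ham95}, a subsequence converges to a complete flow $(M_\infty,g_\infty(t))$, $t\in\intervaL{-\frac\alpha2,0}$, of bounded curvature with $\abs{\Rm}(x_\infty,0)=1$.
Lemma~\ref{lem:euclidean} also shows that $\mu(M_\infty,g_\infty(t),\tau)\geq0$ for all $t$ and $\tau$.

Let $w^2=(4\pi\tau)^{-m/2}\ex^{-f}$ be the conjugate heat kernel of the limit based at $(x_\infty,0)$, with $\tau=-t$.
Perelman's inequality $E_\tau(w)\leq0$ holds on complete flows whose curvature and its derivatives are bounded \cite[\S\,7]{CTY}.
Letting $\eta\nearrow1$ in \eqref{eqn:localise} gives $\int wE_\tau(w)\geq0$.
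Hence $E_\tau(w)\equiv0$, and \eqref{eqn:perelman} with $V=0$ yields $\Ric+\nabla^2f=g_\infty/(2\tau)$.
The vector field $\nabla f$ grows at most linearly, and its flow identifies the metrics $g_\infty(t)/\tau$.
So $\tau\sup\abs{\Rm}$ is constant in time.
It tends to zero as $\tau\searrow0$, which contradicts $\abs{\Rm}(x_\infty,0)=1$.
\end{proof}

\subsection{Smoothness up to time zero}

\begin{lem}[Uniform curvature bounds]\label{lem:bounds}
There is $T'>0$ such that $\abs{\nabla^k\Rm}$ is bounded in $\{h>\frac34,\ t\leq T'\}$ for every $k\geq0$.
\end{lem}

\begin{proof}
Choose $\frac12<a_0<a_1<\dots<\frac34$.
We show by induction that $\abs{\nabla^k\Rm}$ is bounded in $\{h>a_k,\ t\leq T'\}$.

Where $\Rm\neq0$, we have $\Box\abs{\Rm}\leq c_m\abs{\Rm}^2$.
Let $\kappa(t)$ solve $\kappa'=c_m\kappa^2$ with $\kappa(0)>\sup_{\supp\chi}\abs{\Rm_{g_0}}$.
By Lemma~\ref{lem:pseudolocality} we can choose $T'$ such that $\kappa$ is finite on $[0,T']$ and $4c_mt\abs{\Rm}\leq1$ in $\{h>\frac12,\ t\leq T'\}$.
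In this set, $q=t^{-1/2}(\abs{\Rm}-\kappa)$ satisfies
\[
\Box q\leq\Bigl(c_m(\abs{\Rm}+\kappa)-\frac1{2t}\Bigr)q\leq0\quad\text{where }q>0.
\]
On any compact subset of $U\cap\{\chi>0\}$, the function $q$ is negative for small $t$.
Proposition~\ref{prop:MP} with $a=\frac12$ and $\beta=\frac32$ proves the case $k=0$.

Let $k\geq1$ and $a=a_{k-1}$.
For a large constant $C_1$, the function
\[
F=\bigl(C_1+\abs{\nabla^{k-1}\Rm}^2\bigr)\abs{\nabla^k\Rm}^2
\]
satisfies $\Box F\leq-cF^2+cC_2^2$ in $\{h>a\}$ with constants $c,C_2>0$, by Shi's computation \cite{Shi} and the induction hypothesis.
We enlarge $C_2$ so that it exceeds the initial values of $F$ on $\supp\chi$.
Let
\[
q=\Bigl(F-C_2-\frac{6\ell^2}{c(h-a)^2}\Bigr)_+\quad\text{in }\{h>a\},
\]
and $q=0$ elsewhere.
Then $q$ is continuous, and Lemma~\ref{lem:lipschitz} gives $\Box q\leq-cq^2$ where $q>0$.
Hence $q\leq\frac1{ct}$ by Lemma~\ref{lem:MP}\,\ref{it:quadratic}.
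Proposition~\ref{prop:MP} with $\beta=1$ now bounds $q$, and thus $F$, in $\{h>a_k\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:removability}]
Let $\iota\colon U\to M$ be the inclusion.
Given $p\in N$, choose $\chi$ equal to $1$ on a coordinate ball $B\Subset X$ around $p$.
By Lemma~\ref{lem:bounds} there is $r_0>0$ with $r_0^2\leq T'$ and $(2+3m)\ell r_0\leq\frac1{32}$ such that $\Ric\leq(m-1)r_0^{-2}g$ in $\{h>\frac34,\ t\leq T'\}$.

Suppose that $h(y,\cdot)\geq\frac78$ on an interval in $\intervaL{0,r_0^2}$.
During this interval the balls $B_{g(t)}(y,r_0)$ lie in $\{h>\frac34\}$.
Lemma~\ref{lem:distance} applied to $\pm h/\ell$ shows that $h(y,\cdot)$ oscillates by at most $\frac1{32}$ there.
By continuity, if $h(y,t)>\frac{15}{16}$ for one $t\in\intervaL{0,r_0^2}$, then this oscillation bound holds on all of $\intervaL{0,r_0^2}$.

Consider the open set $W=\{h(\cdot,r_0^2)>\frac{15}{16}\}\subset M$.
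All derivatives of the curvature are bounded in $W\times\intervaL{0,r_0^2}$.
Hence the flow extends smoothly to $W\times[0,T]$, and $g(0)$ is uniformly equivalent to $g(r_0^2)$ in $W$.
By \eqref{eqn:initial}, $\iota(B\setminus N)$ lies in the closed set $\{h(\cdot,r_0^2)\geq\frac{31}{32}\}\subset W$.

By \eqref{eqn:codim}, the $(m-1)$-dimensional Hausdorff measure of $N$ vanishes.
Any two points of $B\setminus N$ can therefore be joined in $B\setminus N$ by a path whose length is comparable to their distance.
So $\iota$ is Lipschitz as a map from $B\setminus N$ to the complete manifold $(M,g(r_0^2))$, and it extends continuously to a map $B\to W$.
Away from $N$ it is a local isometry from $g_0$ to $g(0)$.
In coordinates near $p$ and $\iota(p)$ it thus satisfies
\[
\partial_i\partial_j\iota^a=\Gamma(g_0)_{ij}^k\,\partial_k\iota^a-\bigl(\Gamma(g(0))_{bc}^a\circ\iota\bigr)\,\partial_i\iota^b\,\partial_j\iota^c.
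\]
By induction, all derivatives of $\iota$ are bounded near $p$ in $B\setminus N$.
Each of them is then Lipschitz and extends across $N$.
Hence $\iota$ extends smoothly to $p$ as a local isometry.

We have obtained a local diffeomorphism $\iota\colon X\to M$, and the flow is smooth up to time zero on its image.
It is injective on the open dense set $U$.
If two points had the same image, so would two nearby points of $U$.
Therefore $\iota$ is an open embedding.
If $X$ is closed, then $\iota(X)$ is open and closed in $M$, so $M=X$ and Hamilton's uniqueness theorem \cite{Ham82} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonexistence}]
We may assume that $X$, and hence $X\setminus N$, is connected.
Given such a flow, Theorem~\ref{thm:removability} with $M=U$ extends the identity of $X\setminus N$ to an injective map $X\to X\setminus N$.
This is impossible because $N\neq\emptyset$.
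\end{proof}

\appendix
\section{Auxiliary results}

The following known facts hold for any complete Ricci flow which is smooth on $M\times[s,T]$.
They go back to Perelman \cite{Per} and Chen \cite{Chen}.
We include the short proofs to show that no curvature bound enters.

We call a continuous function a \emph{supersolution in the barrier sense} if at every point with $t>s$ it is touched from above, in a backward neighbourhood, by a smooth function $\psi$ with $\Box\psi\geq0$ at that point.

\begin{lem}[Distance function]\label{lem:distance}
Let $y\in M$ and $r_0>0$.
Suppose that $\Ric\leq(m-1)r_0^{-2}g$ in $B_{g(t)}(y,r_0)$ for all $t\in[s,T]$; this always holds if $r_0$ is small.
Then there is a proper function $d\geq0$ on $M\times[s,T]$ which is $1$-Lipschitz in space and a strict supersolution in the barrier sense.
Moreover, every supersolution $\varrho$ in the barrier sense which is bounded from below and $1$-Lipschitz at time $s$ satisfies
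\[
\varrho(y,s)\leq\varrho(y,T)+2r_0+\frac{3m(T-s)}{r_0}.
\]
\end{lem}

\begin{proof}
By \cite[Lemma 8.3\,(a)]{Per}, we have $\Box\dist_{g(t)}(y,\cdot)\geq-2m/r_0$ outside $B_{g(t)}(y,r_0)$, with upper barriers of unit gradient.
Let $\varphi$ be smooth with $0\leq\varphi''\leq1/r_0$, $\varphi(z)=2r_0$ for $z\leq r_0$, and $\varphi(z)=z$ for $z\geq3r_0$.
Then
\[
d(x,t)=\varphi\bigl(\dist_{g(t)}(y,x)\bigr)+\frac{3m(t-s)}{r_0}
\]
is a strict supersolution.
It is continuous and proper, because closed balls of each $g(t)$ are compact and the metrics vary continuously on them.
The proper function $\varrho+d$ attains its minimum, and it can do so only at time $s$.
At that time it is at least $\varrho(y,s)$.
We evaluate it at $(y,T)$.
\end{proof}

\begin{lem}[Maximum principles]\label{lem:MP}
Let $q$ be continuous on $M\times[s,T]$ and smooth in $\{q>0,\ t>s\}$.
\begin{enumerate}[label={\normalfont(\roman*)}]
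\item\label{it:quadratic}
Suppose that $\Box q\leq-cq^2$ in this set for some $c>0$.
Then $q\leq\frac1{c(t-s)}$.
If in addition $q(\cdot,s)\leq0$, then $q\leq\frac6{c(L-d)^2}$ in $\{d<L\}$ for every $L$, and hence $q\leq0$.
The local bound requires the hypotheses only in $\{d\leq L\}$.
\item\label{it:bounded}
Suppose that $\Box q\leq0$ in this set, that $q$ is bounded from above, and that $q(\cdot,s)\leq0$.
Then $q\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $\frac1{c(t-s)}$ and $\frac6{c(L-d)^2}$ satisfy $\Box\psi\geq-c\psi^2$ in the barrier sense, and so does their sum.
If $\psi$ is such a function, then $q-\psi$ has no positive maximum in $\{d<L,\ t>s\}$.
Letting $L\to\infty$ proves \ref{it:quadratic}.
For \ref{it:bounded} we may assume $q\leq1$ and apply \ref{it:quadratic} to $\ex^{-(t-s)}q$ with $c=1$.
\end{proof}

\begin{lem}[Gradient of heat solutions]\label{lem:gradient}
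If $\phi$ is Lipschitz with compact support, then $\abs{\nabla P_s\phi}^2\leq P_s\abs{\nabla\phi}_{g(s)}^2$.
\end{lem}

\begin{proof}
By approximation and scaling we may assume that $\phi$ is smooth and $\abs\phi\leq1$.
Along the Ricci flow, $h=P_s\phi$ satisfies $\Box\abs{\nabla h}^2=-2\abs{\nabla^2h}^2$.
For $G=(9+h^2)\abs{\nabla h}^2$ we obtain
\[
\Box G\leq-18\abs{\nabla^2h}^2+8\abs{\nabla^2h}\abs{\nabla h}^2-2\abs{\nabla h}^4\leq-\tfrac1{100}G^2.
\]
Lemma~\ref{lem:MP}\,\ref{it:quadratic} applied to $G-\sup G(\cdot,s)$ shows that $\abs{\nabla h}$ is bounded.
The claim follows from Lemma~\ref{lem:MP}\,\ref{it:bounded} applied to $\abs{\nabla h}^2-P_s\abs{\nabla\phi}_{g(s)}^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} R.~H. Bamler and E.~Chen, \emph{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.

\bibitem{BG} P.~Burkhardt-Guim, \emph{Smoothing $L^\infty$ Riemannian metrics with nonnegative scalar curvature outside of a singular set}, arXiv:2406.04564.

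\bibitem{CTY} A.~Chau, L.-F. Tam and C.~Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. \textbf{63} (2011), 55--85.

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009), 363--382.

\bibitem{Chow} B.~Chow et al., \emph{The Ricci flow: techniques and applications. Part III}, Math. Surveys Monogr. 163, Amer. Math. Soc., 2010.

\bibitem{GT} G.~Giesen and P.~M. Topping, \emph{Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations \textbf{36} (2011), 1860--1880.

\bibitem{Ham82} R.~S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{Ham95} R.~S. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. \textbf{117} (1995), 545--572.

\bibitem{HaPo} R.~Harvey and J.~Polking, \emph{Removable singularities of solutions of linear partial differential equations}, Acta Math. \textbf{125} (1970), 39--56.

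\bibitem{HP1} S.~Huang and Z.~Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{HP2} S.~Huang and Z.~Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.

\bibitem{JN} W.~Jiang and A.~Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021), 107--222.

\bibitem{LT1} M.-C. Lee and L.-F. Tam, \emph{Continuous metrics and a conjecture of Schoen}, arXiv:2111.05582.

\bibitem{LT2} M.-C. Lee and L.-F. Tam, \emph{Some local maximum principles along Ricci flows}, Canad. J. Math. \textbf{74} (2022), 329--348.

\bibitem{Per} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Rot} O.~S. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators}, J. Funct. Anal. \textbf{42} (1981), 110--120.

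\bibitem{S1} M.~B. Schulz, \emph{Instantaneously complete Yamabe flow on hyperbolic space}, Calc. Var. Partial Differential Equations \textbf{58} (2019), arXiv:1612.02745.

\bibitem{S2} M.~B. Schulz, \emph{Unconditional existence of conformally hyperbolic Yamabe flows}, Anal. PDE \textbf{13} (2020), arXiv:1811.08798.

\bibitem{S3} M.~B. Schulz, \emph{Incomplete Yamabe flows and removable singularities}, J. Funct. Anal. \textbf{278} (2020), arXiv:1907.02059.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

\bibitem{ST} Y.~Shi and L.-F. Tam, \emph{Scalar curvature and singular metrics}, arXiv:1611.04056.

\bibitem{Top} P.~M. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015), 1477--1492.

\bibitem{Wang} B.~Wang, \emph{The local entropy along Ricci flow. Part A: the no-local-collapsing theorems}, Camb. J. Math. \textbf{6} (2018), 267--346.

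\end{thebibliography}

\end{document}
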